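# When does the Brunn–Minkowski inequality imply the curvature-dimension condition?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Brunn–Minkowski inequality BM(K,N) is equivalent to the curvature-dimension condition CD(K,N) on every finite-dimensional RCD space. For N<∞ the equivalence holds for every measure of full support on such a space. It was previously known for smooth weighted Riemannian manifolds. We also show that the equivalence fails for general metric measure spaces. The main new tool is a Lipschitz Monge–Mather estimate that depends only on a lower Ricci bound and an upper dimension bound.

## 1. Introduction

Let $(X,d)$ be a proper geodesic space and $\mathfrak m$ a Radon measure of full support. Geodesics are minimizing and have constant speed, and $e_t(\gamma)=\gamma_t$. For compact sets $A,B$ and $\lambda\in(0,1)$, put
$$M_\lambda(A,B)=\{\gamma_\lambda:\ \gamma:[0,1]\to X\text{ a geodesic},\ \gamma_0\in A,\ \gamma_1\in B\}.$$
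Let $\Theta$ be the minimum of $d$ on $A\times B$ if $K\ge0$, and the maximum if $K<0$. For $1<N<\infty$ set
$$\tau^{(\lambda)}_{K,N}(\ell)=\lambda^{1/N}\left(\frac{\sin(\lambda\ell\sqrt{K/(N-1)})}{\sin(\ell\sqrt{K/(N-1)})}\right)^{1-1/N}.$$
As usual, this is read with $\sinh$ if $K<0$, as $\lambda$ if $K\ell=0$, and as $+\infty$ if $K\ell^2\ge(N-1)\pi^2$.

The space satisfies **BM(K,N)** if, for all $\lambda$ and all compact $A,B$ of positive measure,
$$\mathfrak m(M_\lambda(A,B))^{1/N}\ge\tau^{(1-\lambda)}_{K,N}(\Theta)\,\mathfrak m(A)^{1/N}+\tau^{(\lambda)}_{K,N}(\Theta)\,\mathfrak m(B)^{1/N}.$$
For $N=\infty$ the inequality is
$$\log\mathfrak m(M_\lambda(A,B))\ge(1-\lambda)\log\mathfrak m(A)+\lambda\log\mathfrak m(B)+\tfrac K2\lambda(1-\lambda)\Theta^2 .$$

Let $\pi$ be a $W_2$-optimal geodesic plan whose marginals $\mu_t=(e_t)_\#\pi$ are absolutely continuous. Write $J_t(\gamma)=\frac{d\mu_t}{d\mathfrak m}(\gamma_t)^{-1}$ and $\ell=d(\gamma_0,\gamma_1)$, and consider
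$$J_t^{1/N}\ge\tau^{(1-t)}_{K,N}(\ell)\,J_0^{1/N}+\tau^{(t)}_{K,N}(\ell)\,J_1^{1/N},\tag{1.1}$$
with the analogous logarithmic inequality for $N=\infty$. The Lott–Sturm–Villani condition **CD(K,N)** asks that any two compactly supported probability measures $\mu_0,\mu_1\ll\mathfrak m$ be joined by a plan for which (1.1) holds after integration, for all $t$ and with every $N'\ge N$ in place of $N$. It suffices that, for each $t$, (1.1) holds $\pi$-a.e. with the exponent $N$ [St, II, Prop. 4.2].

### Previous results

CD(K,N) always implies BM(K,N) [St], extending the Riemannian theorem of [CMS]. The converse would characterize Ricci bounds by volumes of midpoint sets, with no optimal transport. To my knowledge, the best results on the converse are these.

- Borell [Bo] characterized the measures on Euclidean space that satisfy BM(0,N).
- Magnabosco, Portinale and Rossi [MPR1] proved the converse for smooth weighted Riemannian manifolds. Assouline [As] gave a shorter argument that also covers magnetic geodesics, for the Riemannian volume.
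- For essentially non-branching spaces, [MPR2] proved that CD(K,N) is equivalent to a *strong* Brunn–Minkowski inequality, in which $M_\lambda(A,B)$ is replaced by the support of the Wasserstein interpolant. They left the equivalence with BM(K,N) itself open, and identified the comparison of these two sets as the obstacle. See [Fa] for Lorentzian analogues.

### New results

**Theorem A.** *Suppose $(X,d)$ carries a measure $\mathfrak m_0$ of full support such that $(X,d,\mathfrak m_0)$ is $\mathrm{RCD}(K_0,N_0)$ for some $K_0\in\mathbb R$ and $N_0<\infty$. Then, for every Radon measure $\mathfrak m$ of full support, every $K\in\mathbb R$ and every $N\in(1,\infty)$,*
$$(X,d,\mathfrak m)\text{ satisfies }\mathrm{BM}(K,N)\iff(X,d,\mathfrak m)\text{ satisfies }\mathrm{CD}(K,N).$$
*The same holds for $N=\infty$ if $\mathfrak m$ and $\mathfrak m_0$ have the same null sets.*

No relation between $(K,N)$ and $(K_0,N_0)$ is assumed. The theorem covers all finite-dimensional Alexandrov spaces and all Ricci limit spaces, collapsed or not. Taking $\mathfrak m=\mathfrak m_0$, a finite-dimensional RCD space is RCD(K,N) if and only if it satisfies BM(K,N).

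**Theorem B.** *There is $c>0$ such that $X=[-1,1]\times\mathbb R^5$, with*
$$d\big((t,x),(t',x')\big)^2=|t-t'|^2+\|x-x'\|_\infty^2,\qquad \mathfrak m=(1+c|t|)\,dt\,dx,$$
*satisfies $\mathrm{BM}(0,8)$ but does not satisfy $\mathrm{CD}(K,N)$ for any $K\in\mathbb R$ and $N\in(1,\infty]$.*

With Lebesgue measure this space is CD(0,6), being a convex subset of a normed space [Vi]. So "RCD" cannot be replaced by "CD" in the hypothesis of Theorem A. The example has branching geodesics. The question for essentially non-branching spaces that carry no RCD measure is not settled here.

**Theorem C.** *Let $\gamma,\eta:[0,1]\to X$ be geodesics in an $\mathrm{RCD}(K_0,N_0)$ space, $N_0<\infty$, lying in a set of diameter at most $R$. Suppose that*
$$d(\gamma_0,\gamma_1)^2+d(\eta_0,\eta_1)^2\le d(\gamma_0,\eta_1)^2+d(\eta_0,\gamma_1)^2 .$$
*Then $d(\gamma_t,\eta_t)\le C(K_0,N_0,R,\varepsilon)\,d(\gamma_s,\eta_s)$ for all $s,t\in[\varepsilon,1-\varepsilon]$.*

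On manifolds this is the Monge–Mather shortening lemma, whose usual constants depend on the smooth geometry [Vi, Ch. 8]. Under Ricci bounds, Colding and Naber [CN] proved infinitesimal and averaged estimates, and [BDS] proved estimates outside sets of small measure. Theorem C holds for every pair of geodesics. In particular it contains Deng's theorem that these spaces are non-branching [De].

### Method

Section 3 proves Theorem C by following the overlap of two heat kernels whose centres move along the two geodesics. Heat smoothing along a geodesic goes back to [CN], and pairing the Bakry–Émery estimate with the Hamilton–Jacobi equation goes back to Kuwada [Ku].

Section 4 shows that the cost of switching between nearby transport geodesics is asymptotically quadratic. This replaces Jacobi fields.

Section 5 linearizes the midpoint map, as in [As], and tests BM on suitably aligned boxes, as in [MPR1]. Section 6 proves Theorem B and is independent of Sections 2–5.

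## 2. Standard facts

In Sections 2–5, $(X,d,\mathfrak m_0)$ is $\mathrm{RCD}(-\kappa,N_0)$ with $\kappa>0$ and $1<N_0<\infty$, and $X$ is not a point. The space is proper, geodesic and locally doubling.

For locally Lipschitz $g$, let $|\nabla g|$ be the local Lipschitz constant. Almost everywhere, $|\nabla g|^2$ is a quadratic form in $g$, and its polarization $\langle\nabla\cdot,\nabla\cdot\rangle$ obeys the usual calculus rules. Let $P_\theta$ be the heat semigroup and $p_\theta$ its symmetric kernel, which has mass one. We always take $0<\theta\le1$. Unmarked integrals over $X$ are against $\mathfrak m_0$.

**(F1) Heat kernel bounds** [JLZ]. With $V=\mathfrak m_0(B_{\sqrt\theta}(x))$ and the gradient taken in either variable,
$$p_\theta(x,y)\ge\frac{e^{-d(x,y)^2/3\theta}}{CV},\qquad p_\theta(x,y)+\sqrt\theta\,|\nabla p_\theta|(x,y)\le\frac{Ce^{-d(x,y)^2/5\theta}}{V}.$$
Together with the Bishop–Gromov inequality, these give
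$$\int\frac{|\nabla p_\theta(x,\cdot)|^2}{p_\theta(x,\cdot)}\le\frac C\theta,\qquad\|p_\theta(x,\cdot)-p_\theta(x',\cdot)\|_{L^1}\le\frac{C\,d(x,x')}{\sqrt\theta}.$$

**(F2) Bakry–Émery estimate** [AGS, AGMR]. If $g$ is Lipschitz with compact support, then $|\nabla P_\theta g|^2\le e^{2\kappa\theta}P_\theta(|\nabla g|^2)$ at every point.

**(F3) Integrated Laplacian comparison.** If $d(x,y)\le R$, then
$$P_\theta\big(d(\cdot,y)^2\big)(x)\le d(x,y)^2+C(\kappa,N_0,R)\,\theta .$$
This is the space-time Wasserstein contraction of [EKS] with one time equal to zero.

**(F4) Rectifiability** [MN, KM, BS]. There is an integer $n\ge1$ with the following property. For each $\delta>0$, countably many Borel sets $U$ cover almost all of $X$, and each has a $(1+\delta)$-bi-Lipschitz chart $\xi:U\to\mathbb R^n$ with $\xi_\#(\mathfrak m_0|_U)\ll\mathcal L^n$. By Lebesgue differentiation, for a.e. $x$ the ratio $\mathfrak m_0(B_r(x))/r^n$ stays between two positive constants as $r\to0$.

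**(F5) Optimal plans** [CMo], [CMi, Prop. 9.1]. Let $\mu_0\ll\mathfrak m_0$ and $\mu_1$ be compactly supported probability measures. They are joined by a unique optimal geodesic plan $\pi$. For each $t<1$ we have $\mu_t\ll\mathfrak m_0$ and
$$J^0_t\ge\tau^{(1-t)}_{-\kappa,N_0}(\ell)^{N_0}\,J_0^0\qquad\pi\text{-a.e.},$$
where $J^0$ denotes $J$ computed with $\mathfrak m_0$.

**(F6) Measure rigidity** [Ke]. Call $\mathfrak m$ *qualitatively non-degenerate* if each ball admits a function $f:(0,1)\to(0,\infty)$, with $\limsup_{\lambda\to0}f(\lambda)>\frac12$, such that $\mathfrak m(M_\lambda(A,\{x\}))\ge f(\lambda)\mathfrak m(A)$ for all Borel sets $A$ and points $x$ in that ball. On a non-branching space, any two such measures have the same null sets.

## 3. A stability estimate for geodesics

For $s<t$ put $c_{st}(x,y)=d(x,y)^2/(2(t-s))$. If $s<\rho<t$, then
$$c_{st}(x,y)\le c_{s\rho}(x,z)+c_{\rho t}(z,y),$$
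with equality exactly when $z=\sigma_\rho$ for some geodesic $\sigma:[s,t]\to X$ from $x$ to $y$.

Let $\varphi,\psi$ be continuous functions on compact sets $Z_0,Z_1$ with $\psi(y)-\varphi(x)\le c_{01}(x,y)$. A geodesic $\gamma:[0,1]\to X$ from $Z_0$ to $Z_1$ is *calibrated* if equality holds at $(\gamma_0,\gamma_1)$. By Kantorovich duality, all geodesics in the support of a compactly supported optimal plan are calibrated by one such pair.

For $0<t<1$ define
$$u_t(z)=\min_{x\in Z_0}\big(\varphi(x)+c_{0t}(x,z)\big),\qquad v_t(z)=\max_{y\in Z_1}\big(\psi(y)-c_{t1}(z,y)\big).$$
These functions are locally Lipschitz in $(t,z)$ and grow at most quadratically. They satisfy
$$u_t(y)-u_s(x)\le c_{st}(x,y),\qquad v_t(y)-v_s(x)\le c_{st}(x,y),\qquad v_t\le u_t,\tag{3.1}$$
with equality in all three along calibrated geodesics. Moreover
$$\partial_tu_t+\tfrac12|\nabla u_t|^2\le0\quad\text{a.e.}\tag{3.2}$$
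Indeed, if $r$ is the largest distance from $z$ to a minimizer, then $|\nabla u_t|(z)\le r/t$, and the upper right time derivative is at most $-r^2/2t^2$.

Define the *reduced cost*
$$D_{st}(x,y)=c_{st}(x,y)+u_s(x)-v_t(y).$$
By (3.1) it is nonnegative, vanishes along calibrated geodesics, and satisfies
$$D_{st}(x,y)\le D_{s\rho}(x,z)+D_{\rho t}(z,y).\tag{3.3}$$

Fix $I=[\varepsilon,1-\varepsilon]$ and a bounded set $\Omega$ containing $Z_0$, $Z_1$ and all geodesics under consideration. In this section, constants depend only on $\kappa,N_0,\varepsilon$ and $\operatorname{diam}\Omega$. Applying (F3) at a minimizer or maximizer gives
$$P_\theta u_t\le u_t+C\theta,\qquad P_\theta v_t\ge v_t-C\theta\qquad\text{on }\Omega,\ \text{for } t\in I.\tag{3.4}$$

**Proposition 3.1.** *Let $\gamma$ be calibrated, let $[s,t]\subset I$, and let $\sigma:[s,t]\to\Omega$ be any geodesic. Put $E=D_{st}(\sigma_s,\sigma_t)$. Then*
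$$\max_{\rho\in[s,t]}d(\gamma_\rho,\sigma_\rho)^2\le C\Big(\min_{\rho\in[s,t]}d(\gamma_\rho,\sigma_\rho)^2+(t-s)E\Big).$$

*Proof.* **Step 1: overlap detects distance.** For $f=p_\theta(x,\cdot)$ and $\tilde f=p_\theta(y,\cdot)$, set
$$O_\theta(x,y)=\int\frac{f\tilde f}{f+\tilde f}.$$
Then
$$\tfrac12-O_\theta=\tfrac14\int\frac{(f-\tilde f)^2}{f+\tilde f}\le\tfrac14\|f-\tilde f\|_{L^1}.$$
Also $O_\theta\le\int\min(f,\tilde f)\le C\theta/d(x,y)^2$, by (F3) and Chebyshev's inequality. Using (F1), we find a constant $L$ such that
$$d(x,y)\le\sqrt\theta/L\ \Rightarrow\ O_\theta(x,y)\ge\tfrac25,\qquad d(x,y)\ge L\sqrt\theta\ \Rightarrow\ O_\theta(x,y)\le\tfrac15.\tag{3.5}$$

**Step 2: a moving heat kernel nearly follows $\nabla u$.** Let $f_\rho=p_\theta(\sigma_\rho,\cdot)$, and let $\ell$ be the speed of $\sigma$. By (F1), $f_\rho(y)$ is Lipschitz in $\rho$, with a constant that has Gaussian decay in $y$. So for a.e. $\rho$ the derivative $\dot f$ exists a.e., and the differentiations under the integral below are justified. Fix such a $\rho$, for which (3.2) also holds.

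For compactly supported Lipschitz $g$ we have $\int g\dot f=\frac d{d\rho}P_\theta g(\sigma_\rho)$. Hence (F2) gives
$$\int g\dot f\le\tfrac12e^{2\kappa\theta}\ell^2+\tfrac12\int|\nabla g|^2f.\tag{3.6}$$
By cutting off, this extends to locally Lipschitz $g$ of polynomial growth with $\int|\nabla g|^2f<\infty$. Put
$$\mathsf e_\sigma(\rho)=\tfrac12e^{2\kappa\theta}\ell^2-\frac d{d\rho}\int u_\rho f_\rho .$$
Apply (3.6) to $u_\rho+\alpha g$, expand the square, and use (3.2). For every $\alpha\in\mathbb R$ we get
$$\alpha\Big(\int g\dot f-\int\langle\nabla u_\rho,\nabla g\rangle f\Big)\le\mathsf e_\sigma+\frac{\alpha^2}2\int|\nabla g|^2f.$$
Therefore $\mathsf e_\sigma\ge0$ and
$$\Big|\int g\dot f-\int\langle\nabla u_\rho,\nabla g\rangle f\Big|^2\le2\mathsf e_\sigma\int|\nabla g|^2f.\tag{3.7}$$

The functions $u,v$ are $C$-Lipschitz on $I\times\Omega$ and agree along $\gamma$, so $c_{st}(\sigma_s,\sigma_t)\le E+C$. Using $u\ge v$ and (3.4),
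$$\int_s^t\mathsf e_\sigma=e^{2\kappa\theta}c_{st}(\sigma_s,\sigma_t)+P_\theta u_s(\sigma_s)-P_\theta u_t(\sigma_t)\le C(E+\theta).\tag{3.8}$$
The same estimates hold for $\tilde f_\rho=p_\theta(\gamma_\rho,\cdot)$, with $E$ replaced by $0$.

**Step 3: the drift cancels.** Put $q=f/(f+\tilde f)$, $g=(1-q)^2$ and $\tilde g=q^2$. Direct differentiation gives
$$\frac d{d\rho}O_\theta(\sigma_\rho,\gamma_\rho)=\int g\dot f+\int\tilde g\dot{\tilde f},\qquad f\nabla g+\tilde f\nabla\tilde g=0.$$
We have $\nabla q=q(1-q)(\nabla\log f-\nabla\log\tilde f)$ and $(1-q)f=q\tilde f\le\min(f,\tilde f)$. Thus both $|\nabla g|^2f$ and $|\nabla\tilde g|^2\tilde f$ are at most $8(|\nabla f|^2/f+|\nabla\tilde f|^2/\tilde f)$. By (F1), their integrals are at most $C/\theta$.

Apply (3.7) to $(f,g)$ and to $(\tilde f,\tilde g)$. The two terms containing $\nabla u$ cancel, leaving
$$\Big|\frac d{d\rho}O_\theta(\sigma_\rho,\gamma_\rho)\Big|^2\le\frac C\theta(\mathsf e_\sigma+\mathsf e_\gamma).$$
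By (3.8) and Cauchy–Schwarz, for $\rho,\rho'\in[s,t]$,
$$|O_\theta(\sigma_{\rho'},\gamma_{\rho'})-O_\theta(\sigma_\rho,\gamma_\rho)|^2\le C_1|\rho'-\rho|\,(1+E/\theta).\tag{3.9}$$

**Step 4: conclusion.** Suppose $C_1|\rho'-\rho|\le1/100$, and set
$$\theta_0=L^2d(\sigma_\rho,\gamma_\rho)^2+100C_1(t-s)E.$$
If $\theta_0<\theta\le1$, the overlap at time $\rho$ is at least $2/5$. By (3.9) it changes by less than $1/5$. So (3.5) gives $d(\sigma_{\rho'},\gamma_{\rho'})^2<L^2\theta$.

It follows that $d(\sigma_{\rho'},\gamma_{\rho'})^2\le C\theta_0$. When $\theta_0\ge1$ this holds because $\Omega$ is bounded. Iterating at most $100C_1+1$ times proves the proposition. ∎

*Proof of Theorem C.* The plan $\frac12(\delta_\gamma+\delta_\eta)$ is optimal, so one pair $(\varphi,\psi)$ calibrates both geodesics. Apply Proposition 3.1 with $\sigma=\eta|_I$ and $E=0$. ∎

Two geodesics with the same starting point satisfy the hypothesis of Theorem C. Hence $X$ is non-branching.

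## 4. The reduced cost is asymptotically quadratic

Let $\pi$ be the optimal plan between compactly supported probability measures $\mu_0,\mu_1\ll\mathfrak m_0$. Let $\Gamma\subset\operatorname{supp}\pi$ be Borel with $\pi(\Gamma)>0$, and fix $t_*\in I$. Take $\Omega$ to be a sufficiently large ball. By Theorem C, $e_t$ is injective on $\operatorname{supp}\pi$ for $0<t<1$.

By (F4), (F5) and inner regularity, there is a compact set $\Gamma'\subset\Gamma$, of positive measure and as small in diameter as we wish, with two properties:

- $e_{t_*}(\Gamma')$ lies in the domain of a chart $\xi$;
- $(\xi\circ e_{t_*})_\#(\pi|_{\Gamma'})$ has the same null sets as Lebesgue measure on $S:=\xi(e_{t_*}\Gamma')$.

We use the compact set $S\subset\mathbb R^n$ to label the geodesics of $\Gamma'$. Write $a_\rho$ for the position at time $\rho$ of the geodesic labelled $a$. Theorem C gives
$$C^{-1}|a-b|\le d(a_\rho,b_\rho)\le C|a-b|\qquad(a,b\in S,\ \rho\in I).\tag{4.1}$$
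Since $\mu_\rho\ll\mathfrak m_0$, for each $\rho$ we also have:
$$\text{the preimage of an $\mathfrak m_0$-null set under $a\mapsto a_\rho$ is Lebesgue-null.}\tag{4.2}$$
For labels $a,b$, abbreviate $D_{st}(a_s,b_t)$ to $D_{st}(a,b)$.

**Lemma 4.1.** *For $a,b\in S$ and $s<t$ in $I$,*
$$C^{-1}\frac{|a-b|^2}{t-s}\le D_{st}(a,b)\le C\frac{|a-b|^2}{t-s}.$$

*Proof.* For the lower bound, apply Proposition 3.1 to the geodesic $a$ and a geodesic from $a_s$ to $b_t$, and use (4.1).

For the upper bound, assume $a\ne b$. Put $\rho=(s+t)/2$ and $\sqrt\theta=L\,d(a_\rho,b_\rho)$; we have $\theta\le1$ because $\Gamma'$ is small. The nonnegative functions $D_{s\rho}(a_s,\cdot)$ and $D_{\rho t}(\cdot,b_t)$ vanish at $a_\rho$ and $b_\rho$ respectively. By (F3) and (3.4), their respective integrals against $p_\theta(a_\rho,\cdot)$ and $p_\theta(b_\rho,\cdot)$ are at most $C\theta/(t-s)$.

The minimum of these two kernels has mass at least $2/5$, by (3.5). So at some point the sum of the two functions is at most $C\theta/(t-s)$. Now use (3.3). ∎

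**Lemma 4.2.** *For a.e. $(\rho,a)\in I\times S$ there is a quadratic form $g_{\rho,a}$, with $C^{-1}|w|^2\le g_{\rho,a}(w)\le C|w|^2$, such that*
$$h^{-1}D_{\rho,\rho+h}(a,b)\to g_{\rho,a}(w)\qquad\text{whenever } h\downarrow0,\ b\in S,\ (b-a)/h\to w.$$

*Proof.* The maps $\Phi(\rho,a)=a_\rho$ and $W(\rho,a)=u_\rho(a_\rho)=v_\rho(a_\rho)$ are Lipschitz on $I\times S$. Almost every point $x\in I\times S$ is a density point at which $W$ is differentiable. By Kirchheim's theorem [Ki], at a.e. $x$ there is also a seminorm $|\cdot|_x$ with
$$d(\Phi(x'),\Phi(x))=|x'-x|_x+o(|x'-x|).$$

Fix $\delta>0$. By (4.2), a.e. $x$ is a density point of $\Phi^{-1}(U)$ for some $(1+\delta)$-chart $(U,\xi')$, and $\xi'\circ\Phi$ is differentiable there. So $|\cdot|_x$ is within a factor $1+\delta$ of a Euclidean seminorm. Letting $\delta\to0$ along a sequence shows that $|\cdot|_x$ satisfies the parallelogram law for a.e. $x$.

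The limit in the statement is therefore $\frac12|(1,w)|_x^2-dW_x(1,w)$, a polynomial in $w$ of degree at most two. At a density point every $w$ arises as such a limit. By Lemma 4.1 the polynomial lies between $C^{-1}|w|^2$ and $C|w|^2$, so it has no constant or linear term. ∎

Fix a Borel set of full measure on which Lemma 4.2 holds, and call its points *regular*. The form $g$ is Borel on this set. Given $\zeta\in S$, put
$$S^\delta_\rho=\{a\in S:(\rho,a)\text{ is regular and }\|g_{\rho,a}-g_{\rho,\zeta}\|\le\delta\},\qquad\hat S_\rho^\delta=\{a_\rho:a\in S_\rho^\delta\}.$$
For a.e. $\zeta$, the following holds for a.e. $\rho$ and all $\delta>0$:
$$\mathcal L^n(B_r(\zeta)\setminus S_\rho^\delta)=o(r^n),\qquad\mathfrak m_0(B_r(\zeta_\rho)\setminus\hat S^\delta_\rho)=o(r^n).\tag{4.3}$$
To see this, let $\mathcal U$ run through a countable base of the space of quadratic forms. For fixed $\rho$, apply the Lebesgue density theorem to $\{a:g_{\rho,a}\in\mathcal U\}$ and to its image in $X$. Then use (4.2), (F4) and Fubini's theorem.

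**Proposition 4.3.** *Fix $s<t$ in $I$. For a.e. $\zeta\in S$ there is a positive definite quadratic form $Q_{st}$ such that*
$$\sup_{a,b\in S\cap B_r(\zeta)}|D_{st}(a,b)-Q_{st}(b-a)|=o(r^2).$$

The estimate must hold for *all* pairs $a,b$, because a midpoint set involves all pairs.

*Proof.* Put $\bar s=(s+t)/2$. Choose $\zeta$ satisfying (4.3) and $\liminf_{r\to0}r^{-n}\mathfrak m_0(B_r(\zeta_{\bar s}))>0$. Define
$$Q(w)=Q_{st}(w)=\min\Big\{\int_s^tg_{\rho,\zeta}(\eta(\rho))\,d\rho:\ \int_s^t\eta=w\Big\}.$$
If $G_\rho$ is the matrix of $g_{\rho,\zeta}$, then $Q$ has matrix $\bar G=(\int_s^tG_\rho^{-1}d\rho)^{-1}$. The minimizer is $\eta=G_\rho^{-1}\bar Gw$, and $|\eta|\le C|w|$.

Fix $\delta\in(0,1)$ and let $a,b\in S\cap B_r(\zeta)$. Constants $C$ may depend on $s,t$, but not on $\delta,r,a,b$. The smallness required of $r$ will not depend on $a,b$.

**Upper bound.** Let $\eta$ be the minimizer for $w=b-a$, and let $Y$ be uniformly distributed in the unit ball. Consider the random path from $a$ to $b$
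$$y(\rho)=a+\int_s^\rho\eta+\delta r(\rho-s)(t-\rho)Y.$$
For fixed $\rho\in(s,t)$, the point $y(\rho)$ is uniform in a ball of radius $\delta r(\rho-s)(t-\rho)$ contained in $B_{Cr}(\zeta)$. By (4.3), for a.e. $\rho$ the probability that $y(\rho)\notin S^\delta_\rho$ tends to zero with $r$, uniformly in $a,b$. By dominated convergence, for small $r$ we can fix $Y$ so that
$$T=\{\rho:y(\rho)\in S_\rho^\delta\}$$
has complement of measure at most $\delta$ in $[s,t]$.

On the closed set $T'=\{\rho:y(\rho)\in S\}$, define $F(\rho)=D_{s\rho}(a,y(\rho))$, with $F(s)=0$. For $\rho<\rho'$ in $T'$, (3.3) and Lemma 4.1 give
$$F(\rho')-F(\rho)\le D_{\rho\rho'}(y(\rho),y(\rho'))\le Cr^2(\rho'-\rho).$$
Extend $F$ affinely across the gaps of $T'$. Then $F-Cr^2\rho$ is nonincreasing, so $F'\le Cr^2$ a.e. and $F(t)\le\int_s^tF'$. At a.e. $\rho\in T$, Lemma 4.2 gives
$$F'\le g_{\rho,y(\rho)}(\dot y)\le g_{\rho,\zeta}(\eta)+C\delta r^2.$$
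Hence $D_{st}(a,b)\le Q(b-a)+C\delta r^2$.

**Lower bound.** We first construct a nearly minimizing curve from $a_s$ to $b_t$ that lies in $\hat S^\delta_\rho$ for most times $\rho$.

Let $z_0$ be a midpoint of $a_s$ and $b_t$. By Proposition 3.1 and Lemma 4.1, $d(z_0,\zeta_{\bar s})\le Cr$. The function
$$\mathcal E(z)=c_{s\bar s}(a_s,z)+c_{\bar st}(z,b_t)-c_{st}(a_s,b_t)$$
is nonnegative and vanishes at $z_0$. Take $\theta=\delta r^2$. By (F3) and Markov's inequality, for a suitable $C$ the set
$$Z=\{z:\mathcal E(z)+d(z,z_0)^2\le C\delta r^2\}$$
carries at least half the mass of $p_\theta(z_0,\cdot)$. By (F1) and doubling, $\mathfrak m_0(Z)\ge c_\delta r^n$ with $c_\delta>0$.

Choose $z$ at random in $Z$ according to normalized $\mathfrak m_0$. Join it to $a_s$ and to $b_t$ by the plans of (F5). This gives a random broken geodesic $\omega:[s,t]\to X$ with $\omega_{\bar s}=z$. For each $\rho\in(s,t)$, the law of $\omega_\rho$ is at most $C_{\rho,\delta}\,r^{-n}\mathfrak m_0$.

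By (3.1), each of the two legs has reduced cost at most $D_{st}(a,b)+\mathcal E(z)\le Cr^2$. Compare the first leg with $a$ and the second with $b$, using Proposition 3.1. We obtain $d(\omega_\rho,\zeta_\rho)\le Cr$ for all $\rho$. By (4.3) and dominated convergence, for small $r$ we can fix a realization $\omega$ for which
$$T=\{\rho:\omega_\rho\in\hat S_\rho^\delta\}$$
has complement of measure at most $\delta$.

Now put
$$R(\rho)=\tfrac12\int_s^\rho|\dot\omega|^2-u_\rho(\omega_\rho)+u_s(\omega_s).$$
This function is Lipschitz and nondecreasing, and $R(t)=D_{st}(a,b)+\mathcal E(z)$. Let $T'$ be the closed set of times $\rho$ at which $\omega_\rho$ is the position of some labelled geodesic, and call that label $y(\rho)$. For $\rho<\rho'$ in $T'$,
$$C^{-1}\frac{|y(\rho')-y(\rho)|^2}{\rho'-\rho}\le D_{\rho\rho'}(y(\rho),y(\rho'))\le R(\rho')-R(\rho).$$
Extend $y$ affinely across the gaps of $T'$. It becomes a Lipschitz path from $a$ to $b$ with $\int_s^t|\dot y|^2\le CR(t)\le Cr^2$. By Lemma 4.2, $g_{\rho,y(\rho)}(\dot y)\le R'$ a.e. on $T$.

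Set $w=\int_T\dot y$. Cauchy–Schwarz gives $|b-a-w|\le C\sqrt\delta\,r$, and
$$Q(w)\le\int_Tg_{\rho,\zeta}(\dot y)\le R(t)+C\delta r^2.$$
Therefore $Q(b-a)\le D_{st}(a,b)+C\sqrt\delta\,r^2$. Since $\delta$ was arbitrary, the proposition follows. ∎

## 5. Proof of Theorem A

The next proposition compares midpoint sets with Wasserstein interpolants, the obstacle identified in [MPR2].

**Proposition 5.1.** *Let $\mathfrak m$ be a Radon measure with the same null sets as $\mathfrak m_0$. Let $\pi$ and $\Gamma$ be as in Section 4. Let $0<t_0<t_*<t_1<1$ and $\lambda=(t_*-t_0)/(t_1-t_0)$. Then there are compact sets $\Gamma_r\subset\Gamma$ of positive $\pi$-measure, shrinking to a single geodesic of $\Gamma$ as $r\to0$, such that*
$$\mathfrak m\big(M_\lambda(e_{t_0}\Gamma_r,e_{t_1}\Gamma_r)\big)\le(1+o(1))\,\mathfrak m(e_{t_*}\Gamma_r).$$

*Proof.* Choose $I\supset[t_0,t_1]$, construct $S$ as in Section 4, and put $\hat S=\{a_{t_*}:a\in S\}$. Write $\xi_\#(\mathfrak m|_{\hat S})=\beta\mathcal L^n$; then $\beta>0$ a.e. on $S$. Almost every $\zeta\in S$ has the following properties:

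1. It is a density point of $S$ and a Lebesgue point of $\beta$, with $\beta(\zeta)>0$.
2. $\mathfrak m(B_r(\zeta_{t_*})\setminus\hat S)=o(r^n)$. This follows from Lebesgue differentiation for $\mathfrak m_0$ and (F4).
3. Proposition 4.3 holds at $\zeta$ for $(t_0,t_*)$ and for $(t_*,t_1)$.

Fix such a $\zeta$. Diagonalize the two forms simultaneously. In suitable affine coordinates centred at $\zeta$,
$$Q_{t_0t_*}(w)=\sum_i\alpha_iw_i^2,\qquad Q_{t_*t_1}(w)=\sum_i(1-\alpha_i)w_i^2,\qquad0<\alpha_i<1.$$
Let $\Gamma_r$ be the set of geodesics with labels in $S\cap[-r,r]^n$.

Take $a,b\in S\cap[-r,r]^n$, and let $z$ be any $\lambda$-midpoint of $a_{t_0}$ and $b_{t_1}$. Proposition 3.1 and Lemma 4.1 give $d(z,\zeta_{t_*})\le Cr$. By property 2, the set of all such $z$ outside $\hat S$ has measure $o(r^n)$.

Suppose instead that $z=y_{t_*}$ with $y\in S$. Then $|y|\le Cr$, and $y$ minimizes
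$$x\mapsto D_{t_0t_*}(a,x)+D_{t_*t_1}(x,b)$$
over $S$. Indeed, this function differs by a constant from $c_{t_0t_*}(a_{t_0},x_{t_*})+c_{t_*t_1}(x_{t_*},b_{t_1})$. By Proposition 4.3, for $|x|\le Cr$ it equals
$$|x-x^*|^2+\text{const}+o(r^2),\qquad x^*=\alpha a+(1-\alpha)b,$$
where $\alpha=\operatorname{diag}(\alpha_i)$.

The point $x^*$ lies in $[-r,r]^n$. By property 1, $S$ contains a point within $o(r)$ of $x^*$. Hence $|y-x^*|=o(r)$, uniformly in $a$, $b$ and $z$.

Thus, apart from a set of measure $o(r^n)$, every midpoint has its label in $[-r-o(r),r+o(r)]^n$. Property 1 finishes the proof. ∎

*Proof of Theorem A.* The implication from CD to BM is standard [St]. Assume BM(K,N).

**Step 1: null sets.** Let $N<\infty$. Apply BM(K,N) to a compact set $A$ and the closed ball $\bar B_r(x)$. As $r\to0$, the midpoint sets decrease to $M_\lambda(A,\{x\})$, by properness. So if $A\subset B_R(x)$,
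$$\mathfrak m(M_\lambda(A,\{x\}))\ge\tau^{(1-\lambda)}_{-|K|,N}(R)^N\,\mathfrak m(A).$$
The factor tends to $1$ as $\lambda\to0$. By inner regularity, $\mathfrak m$ is qualitatively non-degenerate, and the same argument applies to $\mathfrak m_0$. Since $X$ is non-branching, (F6) gives $\mathfrak m=w\,\mathfrak m_0$ with $0<w<\infty$ a.e. For $N=\infty$ this is our assumption.

**Step 2: interior times.** Let $\pi$ be the optimal plan between compactly supported $\mu_0,\mu_1\ll\mathfrak m$. Fix $t_0,t_*,t_1,\lambda$ as in Proposition 5.1. We claim that, $\pi$-a.e.,
$$J_{t_*}^{1/N}\ge\tau_{K,N}^{(1-\lambda)}\big((t_1-t_0)\ell\big)J_{t_0}^{1/N}+\tau^{(\lambda)}_{K,N}\big((t_1-t_0)\ell\big)J_{t_1}^{1/N},\tag{5.1}$$
or the logarithmic version if $N=\infty$.

Suppose not. By Lusin's theorem there is a compact set $\Gamma\subset\operatorname{supp}\pi$ of positive measure on which the three functions $J$ are continuous, positive and finite, and on which (5.1) fails everywhere. Take the sets $\Gamma_r$ of Proposition 5.1, shrinking to $\gamma\in\Gamma$. For each of the three times $t$, injectivity of $e_t$ gives
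$$\mathfrak m(e_t\Gamma_r)=\int_{\Gamma_r}J_t\,d\pi=(J_t(\gamma)+o(1))\,\pi(\Gamma_r).$$
Apply BM(K,N) to $e_{t_0}\Gamma_r$ and $e_{t_1}\Gamma_r$, cancel $\pi(\Gamma_r)$, and let $r\to0$. Since $\Theta\to(t_1-t_0)\ell(\gamma)$, Proposition 5.1 yields (5.1) at $\gamma$. This is a contradiction.

**Step 3: endpoints.** We have $J_s=w(\gamma_s)J^0_s$, and (F5) gives $J_s^0\ge(1-o(1))J_0^0$ as $s\to0$. It also gives
$$\mu_s(A)\le\pi\{J_0^0<1/\Lambda\}+C\Lambda\,\mathfrak m_0(A)\qquad(s\le\tfrac12,\ \Lambda>0).$$
So these measures $\mu_s$ are uniformly absolutely continuous. By Lusin's theorem applied to $w$, it follows that $w(\gamma_s)\to w(\gamma_0)$ in $\pi$-measure.

Hence $\liminf J_{t_0}\ge J_0$ a.e. along some sequence $t_0\to0$. By symmetry, $\liminf J_{t_1}\ge J_1$ a.e. along some sequence $t_1\to1$. Passing to the limit in (5.1) gives (1.1) at time $t_*$, $\pi$-a.e. Since $t_*$ is arbitrary, CD(K,N) holds. ∎

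## 6. Proof of Theorem B

We show that in $\ell_\infty^5$ the Brunn–Minkowski inequality holds with a uniform surplus. This surplus then compensates for a non-concave weight. In this section $|A|$ denotes Lebesgue measure.

**Proposition 6.1.** *There is $c>0$ such that, for all compact sets $A,B\subset(\mathbb R^5,\|\cdot\|_\infty)$ of positive measure and all $\lambda\in(0,1)$,*
$$|M_\lambda(A,B)|^{1/6}\ge\big(1+c\lambda(1-\lambda)\big)\big((1-\lambda)|A|^{1/6}+\lambda|B|^{1/6}\big).$$

We use three known results.

- **Stability of Brunn–Minkowski** (Christ; Figalli–Jerison [FJ]). Suppose $\lambda_j\to\lambda\in(0,1)$, and $|A_j|$, $|B_j|$ and $|(1-\lambda_j)A_j+\lambda_jB_j|$ all tend to $1$. Then translates of $A_j$ and $B_j$ lie in a common convex set $\mathcal K_j$ with $|\mathcal K_j|\to1$.
- **The Wulff inequality and its stability** [FMP]. Let $\mathcal K\subset\mathbb R^5$ be a convex body with support function $h_{\mathcal K}$. Then
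$$P_{\mathcal K}(F):=\int_{\partial^*F}h_{\mathcal K}(\nu_F)\ge5|\mathcal K|^{1/5}|F|^{4/5}.$$
If $|\mathcal K|=1$, $|F_j|\to1$ and $P_{\mathcal K}(F_j)\to5$, then translates of $F_j$ converge to $\mathcal K$ in $L^1$.
- **Kneser's inequality** [Kn]. For nonempty compact subsets of a torus $\mathbb T$, $|F+F'|\ge\min(|F|+|F'|,|\mathbb T|)$.

*Proof of Proposition 6.1.* Suppose the inequality fails with $c=1/j$ for $A_j,B_j,\lambda_j$. By symmetry and scaling, assume $\lambda_j\le\frac12$ and $|A_j|=1$. Write $M_j$ for the midpoint set and $\beta_j=|B_j|^{1/6}$. We pass to subsequences freely.

Straight segments are geodesics, so the classical Brunn–Minkowski inequality gives
$$|M_j|^{1/6}\ge(1-\lambda_j+\lambda_j\beta_j^{6/5})^{5/6}.$$
If $|\beta_j-1|\ge\delta$, strict convexity of $s^{6/5}$ makes the right side at least $(1+c_\delta\lambda_j)(1-\lambda_j+\lambda_j\beta_j)$, with $c_\delta>0$. Hence
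$$|B_j|\to1,\qquad|M_j|\le1+o(\lambda_j).\tag{6.1}$$

Below we apply a common volume-preserving linear map to the sets, and translate $A_j$ and $B_j$ separately, moving $M_j$ accordingly. The original distance between $x\in A_j$ and $y\in B_j$ then becomes $F_j(y-x)$, where $F_j$ is a maximum of ten nonconstant affine functions. We have
$$F_j\text{ constant on }[y-x-w,\ y-x+w]\quad\Longrightarrow\quad(1-\lambda_j)x+\lambda_j(y+w)\in M_j.\tag{6.2}$$
Indeed, the distances from this point to the endpoints are $\lambda_jF_j(y-x+w)$ and $(1-\lambda_j)F_j(y-x-\frac{\lambda_j}{1-\lambda_j}w)$.

**Claim.** *Suppose that $B_j$ converges to a convex body $\mathcal K$ in the Hausdorff distance. Then there are a point $x_0\in\partial\mathcal K$ with a unique outer unit normal $\nu$, an open ball $U$ centred at $x_0$, and points $y_j^*\to y^*$, such that $\nu\cdot(y^*-x_0)>0$ and, for large $j$,*
$$(1-\lambda_j)(A_j\cap U)+\lambda_jy^*_j\subset M_j.$$

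*Proof of the claim.* Let $\mathcal P_j^i$, $1\le i\le10$, be the closed convex set on which $F_j$ equals its $i$-th affine function. Let $H^i_j$ be the kernel of the linear part of that function. We may assume $H^i_j\to H^i$, and $\mathcal P^i_j\to\mathcal P^i$ in the Kuratowski sense.

The limits $\mathcal P^i$ with nonempty interior cover $\mathbb R^5$. By convexity, each compact subset of $\operatorname{int}\mathcal P^i$ lies in $\mathcal P_j^i$ for large $j$. For those limits that have nonempty interior and contain $0$, let $\mathcal C^i=\bigcup_{s>0}s\operatorname{int}\mathcal P^i$. These are at most ten open convex cones, and their union is dense.

Choose five smooth boundary points of $\mathcal K$ with linearly independent normals $\nu_1,\dots,\nu_5$. The hyperplanes $\nu_k^\perp$ cut out $32$ open orthants, and each orthant meets one of the cones. A cone that meets at most one of the hyperplanes meets at most two orthants. Since $2\cdot10<32$, some $\mathcal C^i$ meets two of the hyperplanes. One of these two differs from $H^i$. Call it $\nu^\perp$, and let $x_0$ be the corresponding boundary point.

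Choose $b\in\nu^\perp$ and $r>0$ such that the Euclidean ball $B_{3r}(b)$ lies in $\mathcal P^i$. Since $0\in\mathcal P^i$, also $B_{3\delta r}(\delta b)\subset\mathcal P^i$ for $0<\delta\le1$. Choose $w\in H^i$ with $|w|<r$ and $\nu\cdot w>0$.

As $x_0$ is a smooth point, $\operatorname{dist}(x_0+\delta b,\mathcal K)=o(\delta)$. So we can fix a small $\delta$ and a point $y\in\mathcal K$ with
$$|y-x_0-\delta b|<\delta r/2,\qquad\nu\cdot(y+\delta w-x_0)>0.$$
Let $U=B_{\delta r/2}(x_0)$. Take $y_j\in B_j$ and $w_j\in H_j^i$ converging to $y$ and $w$. For large $j$ and all $x\in U$, the points $y_j-x\pm\delta w_j$ lie in $\bar B_{2\delta r}(\delta b)\subset\mathcal P_j^i$. By (6.2), the claim holds with $y_j^*=y_j+\delta w_j$. ∎

**Case 1: $\lambda_j\to\lambda>0$.** By [FJ] and John's theorem, we may assume $A_j,B_j\subset\mathcal K_j\to\mathcal K$, where $\mathcal K$ is a convex body of volume one. Then $A_j$ and $B_j$ converge to $\mathcal K$ both in $L^1$ and in the Hausdorff distance.

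The set $(1-\lambda_j)A_j+\lambda_jB_j$ lies in $M_j\cap\mathcal K_j$ and has volume at least $1-o(1)$. After shrinking $U$, the extra set given by the claim is disjoint from $\mathcal K_j$ for large $j$. Its volume tends to $(1-\lambda)^5|\mathcal K\cap U|>0$. This contradicts (6.1).

**Case 2: $\lambda_j\to0$.** We drop the index $j$. Put $\mu=\lambda/(1-\lambda)$ and $E=M/(1-\lambda)$. Then
$$A+\mu B\subset E,\qquad|E|\le1+5\mu+o(\mu).$$

*(a) Normalization.* Map a simplex of maximal volume with vertices in $B$ to the simplex with vertices $0,Re_1,\dots,Re_5$, by a volume-preserving affine map. Maximality gives $B\subset[-R,R]^5$, so $R$ is bounded below. We show that it is also bounded above.

The function $\omega(v)=|(A+v)\setminus A|$ is even and subadditive. Since $0\in B$, we have $\omega\le6\mu$ on $\mu B$. Also $|\{\omega\le\frac12\}|\le2$, because $\int|A\cap(A+v)|\,dv=1$.

Let $B^{(k)}$ be the $k$-fold sumset of $B$. The image of $B$ in $\mathbb R^5/R\mathbb Z^5$ has measure at least $|B|/32$. By Kneser's inequality, the image of $B^{(k)}$ has measure at least $\min(k|B|/32,R^5)$. Since $B^{(5k)}\supset R\{0,\dots,k\}^5$,
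$$|B^{(6k)}|\ge k^5\min(k|B|/32,\ R^5).$$
For $k=\lfloor1/(72\mu)\rfloor$ we have $\mu B^{(6k)}\subset\{\omega\le\frac12\}$. As $k\to\infty$ and $\mu k\to1/72$, this shows that $R$ is bounded.

Consequently $B^{(k_0)}$ maps onto the torus for some fixed $k_0$. So every vector in the unit ball is a sum of boundedly many elements of $\pm B$. By subadditivity,
$$\omega(v)\le C(|v|+\mu)\qquad\text{for all }v.\tag{6.3}$$
Let $B_\infty$ be a Hausdorff limit of the sets $B$, and let $\mathcal K$ be its convex hull. Then $0\in\mathcal K$ and $|\mathcal K|\ge|B_\infty|\ge1$.

*(b) Both sets converge to $\mathcal K$.* Let $\chi$ be a standard mollifier at scale $\epsilon=\mu^{1/3}$, and put $f=1_A*\chi$. By (6.3), $\|f-1_A\|_{L^1}\le C\epsilon$. For $b$ in a bounded set, Taylor's formula gives
$$|f(x-\mu b)-f(x)+\mu b\cdot\nabla f(x)|\le C\mu^2\epsilon^{-7}\,|\{x'\in A:|x'-x|<2\epsilon\}|.\tag{6.4}$$
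The right side has integral $O(\mu^{4/3})$.

For every $b\in B$ we have $1_E*\chi\ge f(\cdot-\mu b)$. Take the supremum over $b$ and integrate. This gives
$$\int h_B(-\nabla f)\le5+o(1),\qquad\text{where } h_B(p)=\max_{b\in B}b\cdot p.$$
Since $B$ contains $0$ and the points $Re_i$, and $\int\partial_if=0$, the norms $\|\nabla f\|_{L^1}$ are bounded. So we may replace $h_B$ by $h_{\mathcal K}$.

By the coarea formula, some level set $F=\{f>s\}$ with $s\in[\sqrt\epsilon,1-\sqrt\epsilon]$ has $P_{\mathcal K}(F)\le5+o(1)$. It also satisfies $|F\triangle A|\le C\sqrt\epsilon$. The Wulff inequality forces $|\mathcal K|=1$, so the closed set $B_\infty$ equals $\mathcal K$. By [FMP], after translating $A$ we have $f\to1_{\mathcal K}$ in $L^1$.

*(c) The contradiction.* Apply the claim, so that $(A\cap U)+\mu y^*_j\subset E$. Let $U'$ be a smaller concentric ball whose boundary is null for surface measure on $\partial\mathcal K$. For large $j$ we have $1_E*\chi\ge f(\cdot-\mu y_j^*)$ on $U'$. Put $h^*(p)=\max(h_{\mathcal K}(p),\,y^*\cdot p)$. Using (6.4) again,
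$$\int_{U'}h^*(-\nabla f)+\int_{\mathbb R^5\setminus U'}h_{\mathcal K}(-\nabla f)\le5+o(1).$$
Both integrands are nonnegative, convex and one-homogeneous. Lower semicontinuity on open sets gives
$$\int_{\partial\mathcal K\cap U'}h^*(\nu_{\mathcal K})+\int_{\partial\mathcal K\setminus U'}h_{\mathcal K}(\nu_{\mathcal K})\le5.$$
But $\int_{\partial\mathcal K}h_{\mathcal K}(\nu_{\mathcal K})=5|\mathcal K|=5$. Near $x_0$ the normals are close to $\nu$, so $h^*(\nu_{\mathcal K})>h_{\mathcal K}(\nu_{\mathcal K})$ there. This contradiction proves Proposition 6.1. ∎

*Proof of Theorem B.* Take $c$ from Proposition 6.1, and put $w(t)=1+c|t|$.

**BM(0,8) holds.** Let $t_0,t_1\in[-1,1]$ and $t=(1-\lambda)t_0+\lambda t_1$. Then
$$(1-\lambda)w(t_0)+\lambda w(t_1)\le w(t)+4c\lambda(1-\lambda)\le\big(1+c\lambda(1-\lambda)\big)^6w(t).$$
Let $A,B\subset X$ be compact and $M=M_\lambda(A,B)$. Write $A^t\subset\mathbb R^5$ for the slice at height $t$. The slice $M^t$ contains the $\ell_\infty$-midpoint set of $A^{t_0}$ and $B^{t_1}$. When these two slices have positive measure, Proposition 6.1 and Hölder's inequality give
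$$\begin{aligned}w(t)|M^t|&\ge\big((1-\lambda)w(t_0)+\lambda w(t_1)\big)\big((1-\lambda)|A^{t_0}|^{1/6}+\lambda|B^{t_1}|^{1/6}\big)^6\\&\ge\Big((1-\lambda)\big(w(t_0)|A^{t_0}|\big)^{1/7}+\lambda\big(w(t_1)|B^{t_1}|\big)^{1/7}\Big)^7.\end{aligned}$$
The one-dimensional Borell–Brascamp–Lieb inequality [Bo] now yields
$$\mathfrak m(M)^{1/8}\ge(1-\lambda)\,\mathfrak m(A)^{1/8}+\lambda\,\mathfrak m(B)^{1/8}.$$

**CD(K,N) fails.** CD(K,N) implies CD(K,∞), so it suffices to rule out the latter. Let $\mu_0$ and $\mu_1$ be normalized Lebesgue measure on $[-2s,0]\times[0,1]^5$ and $[0,2s]\times[0,1]^5$.

Under any coupling, the mean displacement in $t$ is $2s$. So translation by $2s$ is the only optimal coupling. Its geodesics are unique, and $\mu_{1/2}$ is normalized Lebesgue measure on $[-s,s]\times[0,1]^5$.

The average of $\log w$ is $cs+O(s^2)$ under $\mu_0$ and $\mu_1$, and $cs/2+O(s^2)$ under $\mu_{1/2}$. Hence
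$$\operatorname{Ent}_{\mathfrak m}(\mu_{1/2})-\tfrac12\operatorname{Ent}_{\mathfrak m}(\mu_0)-\tfrac12\operatorname{Ent}_{\mathfrak m}(\mu_1)=\tfrac12cs+O(s^2).$$
CD(K,∞) would bound the left side by $-Ks^2/2$. This is false for small $s$. ∎

## References

- [AGMR] L. Ambrosio, N. Gigli, A. Mondino, T. Rajala, *Riemannian Ricci curvature lower bounds in metric measure spaces with σ-finite measure*, Trans. Amer. Math. Soc. 367 (2015).
- [AGS] L. Ambrosio, N. Gigli, G. Savaré, *Metric measure spaces with Riemannian Ricci curvature bounded from below*, Duke Math. J. 163 (2014).
- [As] R. Assouline, *Magnetic Brunn–Minkowski inequalities*, arXiv:2606.08626.
- [Bo] C. Borell, *Convex set functions in d-space*, Period. Math. Hungar. 6 (1975).
- [BDS] E. Bruè, Q. Deng, D. Semola, *Improved regularity estimates for Lagrangian flows on RCD spaces*, Nonlinear Anal. 214 (2022).
- [BS] E. Bruè, D. Semola, *Constancy of the dimension for RCD(K,N) spaces via regularity of Lagrangian flows*, Comm. Pure Appl. Math. 73 (2020).
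- [CMi] F. Cavalletti, E. Milman, *The globalization theorem for the curvature-dimension condition*, Invent. Math. 226 (2021).
- [CMo] F. Cavalletti, A. Mondino, *Optimal maps in essentially non-branching spaces*, Commun. Contemp. Math. 19 (2017).
- [CN] T. Colding, A. Naber, *Sharp Hölder continuity of tangent cones for spaces with a lower Ricci curvature bound and applications*, Ann. of Math. 176 (2012).
- [CMS] D. Cordero-Erausquin, R. McCann, M. Schmuckenschläger, *A Riemannian interpolation inequality à la Borell, Brascamp and Lieb*, Invent. Math. 146 (2001).
- [De] Q. Deng, *Hölder continuity of tangent cones in RCD(K,N) spaces and applications to non-branching*, Geom. Topol. 29 (2025).
- [EKS] M. Erbar, K. Kuwada, K.-T. Sturm, *On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces*, Invent. Math. 201 (2015).
- [Fa] O. Farooqui, *The equivalence between timelike Ricci curvature and the timelike Brunn Minkowski inequality on synthetic Lorentzian spaces*, arXiv:2604.11766.
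- [FJ] A. Figalli, D. Jerison, *Quantitative stability for the Brunn–Minkowski inequality*, Adv. Math. 314 (2017).
- [FMP] A. Figalli, F. Maggi, A. Pratelli, *A mass transportation approach to quantitative isoperimetric inequalities*, Invent. Math. 182 (2010).
- [JLZ] R. Jiang, H. Li, H. Zhang, *Heat kernel bounds on metric measure spaces and some applications*, Potential Anal. 44 (2016).
- [Ke] M. Kell, *Transport maps, non-branching sets of geodesics and measure rigidity*, Adv. Math. 320 (2017).
- [KM] M. Kell, A. Mondino, *On the volume measure of non-smooth spaces with Ricci curvature bounded below*, Ann. Sc. Norm. Super. Pisa 18 (2018).
- [Ki] B. Kirchheim, *Rectifiable metric spaces: local structure and regularity of the Hausdorff measure*, Proc. Amer. Math. Soc. 121 (1994).
- [Kn] M. Kneser, *Summenmengen in lokalkompakten abelschen Gruppen*, Math. Z. 66 (1956).
- [Ku] K. Kuwada, *Duality on gradient estimates and Wasserstein controls*, J. Funct. Anal. 258 (2010).
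- [MPR1] M. Magnabosco, L. Portinale, T. Rossi, *The Brunn–Minkowski inequality implies the CD condition in weighted Riemannian manifolds*, arXiv:2209.13424.
- [MPR2] M. Magnabosco, L. Portinale, T. Rossi, *The strong Brunn–Minkowski inequality and its equivalence with the CD condition*, arXiv:2210.01494.
- [MN] A. Mondino, A. Naber, *Structure theory of metric measure spaces with lower Ricci curvature bounds*, J. Eur. Math. Soc. 21 (2019).
- [St] K.-T. Sturm, *On the geometry of metric measure spaces I, II*, Acta Math. 196 (2006).
- [Vi] C. Villani, *Optimal Transport: Old and New*, Springer, 2009.
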